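\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\title{Cocompact lattices in $Sp(m,1)$ have infinite quotients of smaller dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{lemA}{Lemma A}
\newtheorem*{lemB}{Lemma B}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\G{\Gamma}
\def\hG{\widehat\Gamma}
\def\La{\Lambda}
\def\bL{\overline\Lambda}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cK{{\mathcal K}}
\def\cdq{\operatorname{cd}_{\mathbb Q}}

\begin{document}
\maketitle

\begin{abstract}
A cocompact lattice $\G$ in $Sp(m,1)$, $m\geq 2$, or in $F_4^{-20}$ has
rational cohomological dimension equal to the dimension of the symmetric
space. We show that $\G$ has an infinite hyperbolic quotient of strictly
smaller rational cohomological dimension. For cocompact lattices, this
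answers a question of Bestvina and Feighn. The same conclusion holds for the
fundamental group of any closed aspherical smooth manifold of dimension at
least 3, provided the group is hyperbolic and linear.
\end{abstract}

\section{Introduction}

Let $\G$ be a lattice in a connected simple Lie group $G$ with finite center,
and let $X$ be the symmetric space of $G$. When $G$ has rank at least 2,
Bestvina and Feighn \cite{bf} proved that $\G$ has no isometric action with
unbounded orbits on a complete contractible Riemannian manifold of dimension
less than $\dim X$. The analogous statement fails for real and complex
hyperbolic space, where some lattices map onto $\Z$. In the two remaining
cases property (T) excludes such maps, and they asked whether lattices in
$Sp(m,1)$ nevertheless have infinite quotients whose virtual or rational
cohomological dimension is smaller than their own \cite[Section 4]{bf}. We
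write $\cdq$ for rational cohomological dimension. Our main result is:

\begin{thm}\label{main}
Every cocompact lattice $\G$ in $Sp(m,1)$, $m\geq 2$, or in $F_4^{-20}$ has a
non-elementary hyperbolic quotient $Q$ with
$$\cdq Q<\cdq\G=\dim X.$$
\end{thm}

These lattices are hyperbolic groups, so infinite quotients are plentiful.
The difficulty is that the usual constructions keep the fundamental class.
Adding long relators changes homology only in low degrees, and a long Dehn
filling along subgroups of small dimension does not affect the top degree;
see Wang \cite{wang} and Petrosyan and Sun \cite{ps}. This stability is what
makes such quotients useful for building groups of prescribed dimension
\cite{ffsun,ffsauer}. There are also real limits on how far the dimension can
fall. Fr\k{a}czyk and Lowe \cite{fl} showed that every simplicial action of a
cocompact lattice in $F_4^{-20}$ on a contractible 2-complex has a finite
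orbit.

Very little about lattices enters the proof. Recall that a group is {\it
residually $p$} if its normal subgroups of $p$-power index intersect
trivially. A finitely generated linear group is virtually residually $p$ for
some prime $p$ \cite[Chapter 4]{wehrfritz}. We deduce Theorem \ref{main} from
the following statement.

\begin{thm}\label{main2}
Let $\G$ be a hyperbolic group that is virtually residually $p$ for some
prime $p$ and has no nontrivial finite normal subgroup. Suppose that $\G$
acts smoothly, properly discontinuously and cocompactly on a contractible
manifold $X$ of dimension $n\geq 3$, and that the fixed set of every
nontrivial element is empty or has codimension at least 3. Then for every
finite set $E\subset\G$ there are a non-elementary hyperbolic group $Q$ with
$\cdq Q\leq n-1$ and an epimorphism $\G\to Q$ that is injective on $E$.
\end{thm}

In particular, the theorem applies to the fundamental group of a closed
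aspherical smooth $n$-manifold, $n\geq 3$, whenever that group is hyperbolic
and linear. Such a group is therefore a limit of hyperbolic groups of smaller
rational dimension.

Section \ref{sec:filling} collects the facts about Dehn filling that we use,
and Section \ref{sec:reduction} reduces Theorem \ref{main} to Theorem
\ref{main2}. In Section \ref{sec:example} we look at non-orientable
manifolds. There it is enough to kill one orientation reversing element,
because a rational vector equal to its own negative is zero. The lattices of
Theorem \ref{main} contain no such element, and the general proof, in
Sections \ref{sec:proof}--\ref{sec:B}, manufactures substitutes in a larger
group.

The method is as follows. Using a Coxeter group with one generator for each
vertex of a triangulation, we glue copies of $X$ to each other along
top-dimensional cells. The copies fall into two classes, and every top cell
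lies in one copy from each class, so the two fundamental classes are
identified. We make the stabilizers of the first class finite. This kills the
fundamental class rationally, while the second copy of $\G$ survives. The
gluing creates many new top-dimensional cycles. We arrange the commutation
relations so that these can be removed, one orbit of vertices at a time, by
the sign argument of Section \ref{sec:example}.

Several ingredients are borrowed. The Coxeter group comes from the reflection
trick of Davis \cite{davis}, and the cube complex on which it acts is modeled
on one of Charney and Davis \cite{cd}. Replacing infinite simplex groups by
deep finite quotients is an idea of Januszkiewicz and \'Swi\k{a}tkowski
\cite{js}, which we carry out with the machinery of Groves and Manning
\cite{gm:improper}. Propagating the vanishing of a cocycle along commutation
relations is familiar from $\ell^2$-cohomology; compare \cite{pt}.

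Three things are not settled here. The group $Q$ has torsion and we do not
know that it is virtually torsion-free, so we obtain nothing about virtual
cohomological dimension. We do not treat non-uniform lattices, whose
dimension is already $\dim X-1$. Finally, we do not produce an action of $Q$
on a contractible manifold of dimension less than $\dim X$, so the problem
about isometric actions that prompted the question remains open.

\section{A filling lemma}\label{sec:filling}

Let $\La$ be a hyperbolic group. A family $\cP$ of subgroups is {\it almost
malnormal} if, for $P,P'\in\cP$, the group $P\cap gP'g^{-1}$ is infinite only
when $P=P'$ and $g\in P$. We call $\cP$ {\it peripheral} if it is a finite,
almost malnormal family of infinite quasiconvex subgroups. In that case $\La$
is hyperbolic relative to $\cP$ \cite{bowditch}.

A {\it filling} is a quotient $\bL=\La/K$, where $K$ is the normal closure of
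a choice of normal subgroups $N_P\lhd P$, $P\in\cP$. A statement holds for
all {\it sufficiently long} fillings if it holds whenever the $N_P$ avoid a
certain finite subset of $\La\setminus\{1\}$.

\begin{thm}\label{dehn}
Let $\cP$ be a peripheral family in a hyperbolic group $\La$ and let
$E\subset\La$ be finite. All sufficiently long fillings have the following
properties.
\begin{enumerate}
\item The map $\La\to\bL$ is injective on $E$, and $K\cap P=N_P$ for all $P$.
\item If all $P/N_P$ are hyperbolic, then $\bL$ is hyperbolic and those
$P/N_P$ that are infinite form a peripheral family in $\bL$.
\item $K$ is the free product of the groups $tN_Pt^{-1}$, where $P\in\cP$ and
$t$ runs over a suitable set of representatives of $K\backslash\La/P$.
\end{enumerate}
\end{thm}

Parts (1) and (2) are due to Osin \cite{osin:filling} (see also
\cite{gm:filling}). Part (3) is the Cohen--Lyndon property, proved in
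\cite[Theorem 4.8]{gms} and \cite{sun}.

A quasiconvex subgroup $S$ is {\it full} if every infinite intersection
$S\cap gPg^{-1}$ has finite index in $gPg^{-1}$. A filling is an {\it
$S$-filling} if $gN_Pg^{-1}\subset S$ whenever this intersection is infinite.
The next statement is a special case of \cite[Corollary 6.6]{gm:improper}.

\begin{thm}\label{cat0}
Let $\cP$ be a peripheral family in a hyperbolic group $\La$. Suppose that
$\La$ acts cocompactly on a CAT(0) cube complex $\Sigma$, that every
$P\in\cP$ fixes a point, and that the stabilizer of each cube is quasiconvex,
is full, and fixes the cube pointwise. Then $\Sigma/K$ is a CAT(0) cube
complex for every sufficiently long filling that is an $S$-filling for all
cube stabilizers $S$.
\end{thm}

The {\it height} of a finite family $\cS$ of quasiconvex subgroups is the
largest number of distinct cosets $gS$, $S\in\cS$, for which the groups
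$gSg^{-1}$ have infinite common intersection. It is finite, and it is 0
exactly when all members of $\cS$ are finite. The following theorem combines
the height reduction of Agol, Groves and Manning (\cite{agm},
\cite[Appendix]{agol}) with Wise's malnormal special quotient theorem
\cite{wise,agm:msqt}. It is the group theoretic part of the inductive step in
the proof of \cite[Theorem F]{gm:improper}.

\begin{thm}\label{height}
Let $\cS$ be a finite family of quasiconvex, virtually special subgroups of a
hyperbolic group $\La$, of height $h>0$. There are a peripheral family $\cP$
and finite index subgroups $\dot P\subset P$, $P\in\cP$, such that:
\begin{enumerate}
\item Every $S\in\cS$ is full, and every $P\in\cP$ has a finite index
subgroup that is conjugate into a member of $\cS$.
\item Every filling in which each $N_P$ is a finite index subgroup of $\dot
P$ is an $S$-filling for all $S\in\cS$. Its quotient is hyperbolic, and the
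images of the members of $\cS$ are quasiconvex, are virtually special, and
form a family of height less than $h$.
\end{enumerate}
\end{thm}

About virtually special groups we need to know only that they are residually
finite and that they include finitely generated right-angled Coxeter groups.

For a nonempty family $\cP$ of subgroups of a group $\La$, let $\Delta_\cP$
be the kernel of the augmentation $\bigoplus_{P}\Q[\La/P]\to\Q$. For a
$\Q\La$-module $V$ put
$$H_j(\La,\cP;V)=H_{j-1}(\La;\Delta_\cP\otimes V).$$
These groups fit into the usual long exact sequence with $\bigoplus_P
H_*(P;V)$ and $H_*(\La;V)$. The following lemma is a form of the excision
theorem of \cite{ps}. We include its short proof.

\begin{lemma}\label{excision}
Let $\cP$ be a peripheral family in a hyperbolic group $\La$, and let $\bL$
be a sufficiently long filling in which all $P/N_P$ are finite. Then
$$H_j(\bL;V)\cong H_j(\La,\cP;V)$$
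for all $j\geq 2$ and all $\Q\bL$-modules $V$. If $n\geq 2$ and these groups
vanish for all $j\geq n$ and all $V$, then $\cdq\bL\leq n-1$.
\end{lemma}

\begin{proof}
By Shapiro's lemma and Theorem \ref{dehn}(1), $H_j(K;\Q[\La/P])$ is the sum
of the groups $H_j(tN_Pt^{-1};\Q)$ over $t\in K\backslash\La/P$. By Theorem
\ref{dehn}(3), the map $\bigoplus_PH_j(K;\Q[\La/P])\to H_j(K;\Q)$ is
therefore an isomorphism for $j\geq 1$. Hence $H_j(K;\Delta_\cP)=0$ for
$j\geq 1$ and $H_0(K;\Delta_\cP)=\Delta_{\overline\cP}$, where
$\overline\cP=\{P/N_P\}$. The Hochschild--Serre spectral sequence gives
$H_j(\La,\cP;V)\cong H_j(\bL,\overline\cP;V)$. For $j\geq2$ the last group is
$H_j(\bL;V)$, since the members of $\overline\cP$ are finite.

The hyperbolic group $\bL$ is of type $FP_\infty$, and finitely presented
flat modules are projective. So its homological and cohomological dimensions
over $\Q$ agree.
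\end{proof}

\section{Reduction to Theorem \ref{main2}}\label{sec:reduction}

\begin{proof}[Proof of Theorem \ref{main}]
Replace $\G$ by its image in the isometry group of $X$. This image is a
linear hyperbolic group, so it is virtually residually $p$ for some $p$. The
fixed set of a finite normal subgroup is a nonempty $\G$-invariant complete
totally geodesic submanifold. By cocompactness it is all of $X$, so the
subgroup is trivial. The fixed set of a nontrivial isometry is empty or is a
proper totally geodesic submanifold. In quaternionic hyperbolic space of
dimension $4m\geq 8$ and in the Cayley hyperbolic plane, these have
codimension at least 4 \cite{wolf}. Thus Theorem \ref{main2} applies.
\end{proof}

\section{An example: non-orientable manifolds}\label{sec:example}

Let $M$ be a closed aspherical manifold of dimension $n\geq3$ with hyperbolic
fundamental group $\G$, and let $\omega:\G\to\{\pm1\}$ be the orientation
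character. If $r$ generates a maximal cyclic subgroup, then $\{\langle
r\rangle\}$ is a peripheral family. Let $Q$ be the filling with kernel
$\langle r^q\rangle$, where $q$ is large. For a $\Q Q$-module $V$ and $j\geq
3$, Lemma \ref{excision} gives $H_j(Q;V)\cong H_j(\G;V)$. By Poincar\'e
duality,
$$H_n(Q;V)\cong\{x\in V\mid \omega(\gamma)\gamma x=x\text{ for all
}\gamma\in\G\}.$$

If $M$ is not orientable, we can choose $r$ with $\omega(r)=-1$ and take $q$
odd. The condition for $\gamma=r^q$ then reads $-x=x$, so $\cdq Q\leq n-1$.
The same effect of non-orientability lies behind the groups of Bestvina and
Mess \cite{bm} whose rational and integral dimensions differ.

If $M$ is orientable, the formula gives $H_n(Q;\Q)=\Q$, and nothing has been
gained.

\section{Proof of Theorem \ref{main2}}\label{sec:proof}

From now on $\G$, $X$, $n$ and $E$ are as in Theorem \ref{main2}, and
$\omega:\G\to\{\pm1\}$ is the orientation character of $X$. Since
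$\cdq\G=n\geq3$, the group $\G$ is non-elementary.

\subsection{The subgroup $H$}

Choose a residually $p$ normal subgroup $\G_1\subset\ker\omega$ of finite
index in $\G$, and put $\G_{k+1}=[\G_k,\G_k]\G_k^p$. The $\G_k$ are normal
subgroups of finite index in $\G$ with trivial intersection. Set $b=1000$.

\begin{lemma}\label{seed}
There are a nontrivial, malnormal, quasiconvex free subgroup $H\subset\G$ and
a set $B_0\subset\G/H$ of $b$ cosets such that:
\begin{enumerate}
\item For every $k$, we have $H\G_k=\G$, and the image of $H\cap\G_k$ in the
abelianization of $\G_k$ has finite index.
\item $|B_0\cap\gamma B_0|\leq1$ for every $\gamma\neq1$ in $\G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $d\geq2$ so that $\G/\G_2$ is generated by $d$ elements. Run $d+b$
independent lazy simple random walks on $\G$ for a long time, and call the
endpoints $h_1,\dots,h_d,g_1,\dots,g_b$. Since $\G$ has no nontrivial finite
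normal subgroup, a theorem of Maher and Sisto \cite[Theorem 1]{ms} says that
with probability tending to 1 these elements freely generate an undistorted,
hyperbolically embedded subgroup. Such a subgroup is quasiconvex and almost
malnormal, hence malnormal as it is torsion-free. The images of the $h_i$ in
$\G/\G_2$ become equidistributed, so they generate $\G/\G_2$ with probability
bounded away from 0. Fix an outcome with both properties. Let $H=\langle
h_1,\dots,h_d\rangle$ and $B_0=\{g_1H,\dots,g_bH\}$. As a free factor of a
malnormal quasiconvex subgroup, $H$ is malnormal and quasiconvex.

We have $H\G_2=\G$, so $H\cap\G_1$ maps onto $\G_1/\G_2$. For $k\geq2$ this
is the Frattini quotient of the finite $p$-group $\G_1/\G_k$. Thus
$H\cap\G_1$ maps onto $\G_1/\G_k$, and $H\G_k=\G$ for all $k$. It follows
that $H\cap\G_k$ maps onto $\G_k/\G_{k+1}=H_1(\G_k;\Z/p)$. The cokernel of
$H\cap\G_k\to H_1(\G_k;\Z)$ is then finitely generated and $p$-divisible,
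hence finite. This proves (1).

If $\gamma\neq1$ sends $g_iH$ to $g_jH$, then $\gamma=g_jhg_i^{-1}$ with
$h\in H$. The reduced word for $\gamma$ ends in $g_i^{-1}$, so $\gamma$
determines $i$. This proves (2).
\end{proof}

\subsection{Two lemmas}

The first lemma provides a triangulation of $X$ with a family of trees
collapsed, together with a sparse graph in its 1-skeleton. We write
$\G_\sigma$ for the stabilizer of a simplex $\sigma$.

\begin{lemA}
There are a contractible $n$-dimensional flag complex $L$, a simplicial
action of $\G$ on $L$ with finitely many orbits of simplices, and
representatives $o=v_0,v_1,\dots,v_\ell$ of the orbits of vertices, with the
following properties.
\begin{enumerate}
\item $\G_o=H$. Every simplex other than the vertices in $\G o$ has finite
stabilizer, and $\G_\sigma$ fixes $\sigma$ pointwise for all $\sigma$.
\item $L\setminus\G o$ is an orientable PL $n$-manifold, on which $\G$ acts
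with orientation character $\omega$.
\item For $i\geq1$, the vertex $v_i$ has three distinguished neighbors in $\G
v_0\cup\dots\cup\G v_{i-1}$, called its {\rm parents}. They are pairwise
non-adjacent in $L$, and they lie in three distinct free $\G_{v_i}$-orbits.
\item Let $A$ be the graph formed by all $\G$-translates of the edges joining
the $v_i$ to their parents. Then $A$ has no cycles of length 3 or 4.
\end{enumerate}
\end{lemA}

Let $W$ be the right-angled Coxeter group of the graph $A$. It has a
generator $s_v$ of order 2 for each vertex $v$ of $L$, and $s_v$ commutes
with $s_w$ when $vw$ is an edge of $A$. For a set $\sigma$ of vertices, let
$W_\sigma=\langle s_v\mid v\in\sigma\rangle$. A superscript $+$ denotes the
subgroup of words of even length. Put
$$\hG=W\rtimes\G,\qquad \La=W^+\rtimes\G.$$
For $i\geq1$, if $t_1,t_2,t_3$ are the parents of $v_i$, put
$$r_i=(s_{v_i}s_{t_1})(s_{v_i}s_{t_2})(s_{v_i}s_{t_3})
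=s_{v_i}s_{t_1}s_{t_2}s_{t_3}\in W^+.$$
These elements will play the role of $r$ in Section \ref{sec:example}. Let
$$\cR=\{\G,\langle r_1\rangle,\dots,\langle r_\ell\rangle\}.$$

Let $\Sigma$ be the geometric realization of the poset of cosets $wW_\sigma$,
where $w\in W$ and $\sigma$ is a simplex of $L$ or is empty. The group $\hG$
acts on $\Sigma$, with $W$ acting by left multiplication and $\G$ by
conjugation.

\begin{lemB}
For every finite set $E'\subset\La$ there is a normal subgroup $J\lhd\La$,
contained in $W^+$, such that:
\begin{enumerate}
\item $\La/J$ is hyperbolic, and $E'$ injects into it.
\item The members of $\cR$ inject into $\La/J$ and form a peripheral family
there.
\item $\Sigma/J$ is contractible.
\item For every simplex $\sigma$ of $L$, the image $F_\sigma$ of $W_\sigma^+$
in $\La/J$ is finite.
\end{enumerate}
\end{lemB}

We prove Lemmas A and B in Sections \ref{sec:A} and \ref{sec:B}. In the rest
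of this section we deduce the theorem from them.

\subsection{The quotient $Q$}

Apply Lemma B with $E'=s_oEs_o$, and write $\La'=\La/J$. Let $Q$ be the
filling of $(\La',\cR)$ with kernels
$$\G_k\lhd\G\qquad\text{and}\qquad\langle r_i^q\rangle\lhd\langle r_i\rangle,$$
where $k$ and $q$ are large and $q$ is {\it odd}. By Theorem \ref{dehn}, $Q$
is hyperbolic and $E'$ injects into $Q$.

The members of $\cR$ have infinite index in $\La'$, so two maximal virtually
cyclic subgroups can be added to $\cR$ to give a larger peripheral family
\cite{osin:elementary}. Apply Theorem \ref{dehn} to the larger family, with
trivial kernels on the two new members. For large $k$ and $q$ it shows that
$Q$ has two infinite subgroups with finite intersection. So $Q$ is
non-elementary.

The subgroup $\G\subset\La$ has finite image in $Q$. We use the other copy of
$\G$, and let $\psi:\G\to Q$ send $\gamma$ to the image of $s_o\gamma
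s_o\in\La$. This homomorphism is injective on $E$.

\begin{lemma}\label{onto}
$\psi$ is surjective.
\end{lemma}

\begin{proof}
Let $\La_0\subset\La$ be the preimage of $\psi(\G)$. It contains $s_oHs_o=H$
and $\G_k$, so it contains $\G$ by Lemma \ref{seed}(1). It therefore contains
$(s_o\gamma s_o)\gamma^{-1}=s_os_{\gamma o}$ for all $\gamma\in\G$.

Call a vertex $v$ {\it good} if $s_os_v\in\La_0$. The vertices of $\G o$ are
good. The set of good vertices is $\G$-invariant, because $s_os_{\gamma
v}=(s_os_{\gamma o})\gamma(s_os_v)\gamma^{-1}$. Every word of even length in
the generators at good vertices lies in $\La_0$.

Suppose that the parents $t_1,t_2,t_3$ of $v_i$ are good. Then
$r_i^2=(s_{t_1}s_{t_2}s_{t_3})^2$ lies in $\La_0$. So does $r_i^q$, and $q$
is odd, so $r_i\in\La_0$. Since
$r_i=(s_{v_i}s_o)(s_os_{t_1}s_{t_2}s_{t_3})$, the vertex $v_i$ is good. By
induction on $i$ all vertices are good, and $\La_0=\La$.
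\end{proof}

\subsection{The top homology}

\begin{lemma}\label{vanish}
$H_j(\La',\{\G\};V)=0$ for all $j\geq n$ and every $\Q Q$-module $V$.
\end{lemma}

\begin{proof}
{\it Step 1: a resolution of length $n-1$.} Let $Y\subset\Sigma$ be the
subcomplex spanned by the cosets $wW_\sigma$ with $\sigma\neq\emptyset$. The
cosets $W_\sigma$ with $\sigma\neq\emptyset$ span a copy of the barycentric
subdivision $L'$ of $L$, and $\Sigma$ is obtained from $Y$ by attaching a
cone to $wL'$ for each $w\in W$. The group $J$ permutes these cones freely,
and $L'$ is contractible. So $Y/J$ is homotopy equivalent to $\Sigma/J$, and
hence is contractible.

A coset $wW_\sigma$ with $\sigma\neq\emptyset$ contains an even element. So
$Y=W^+L'$, and the $\La$-orbits of simplices of $Y$ correspond bijectively to
the $\G$-orbits of simplices of $L'$. The stabilizer in $\La$ of a simplex
$c=(\sigma_0\subset\dots\subset\sigma_d)$ of $L'$ is
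$W_{\sigma_0}^+\rtimes\G_c$. Consequently the chain map
$$\Q\La'\otimes_{\Q\G}C_*(L';\Q)\longrightarrow C_*(Y/J;\Q)$$
is, in each degree, the direct sum over $\G$-orbits of the surjections
$$\Q[\La'/\G_c]\longrightarrow\Q[\La'/F_{\sigma_0}\G_c].$$
If $\sigma_0$ is a vertex, then $F_{\sigma_0}=1$ and this map is an
isomorphism. Otherwise $\G_c$ and $F_{\sigma_0}$ are finite, and it is a
split surjection of projective $\Q\La'$-modules.

Let $\cK_*$ be the kernel of the chain map. It consists of projective modules
and is a direct summand in each degree. It is supported on the subcomplex
$D\subset L'$ of simplices with $\dim\sigma_0\geq1$, which has dimension
$n-1$. Since $L'$ and $Y/J$ are contractible, the long exact homology
sequence shows that $\cK_*$ is a resolution of
$\Delta_{\{\G\}}=\ker(\Q[\La'/\G]\to\Q)$. This proves the lemma for $j>n$.
For $j=n$ we must show that the complex $(\cK_*\otimes V)_{\La'}$ has no
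nonzero $(n-1)$-cycles.

\medskip\noindent
{\it Step 2: cycles are functions on the vertices.} The complex
$(\cK_*\otimes V)_{\La'}$ is a subcomplex of $(C_*(D;\Q)\otimes V)_\G$. The
action of $\G$ on $D$ has finite stabilizers, so summing over $\G$ identifies
the latter with the complex of $\G$-invariant locally finite $V$-valued
chains on $D$. If a chain comes from $(\cK_*\otimes V)_{\La'}$, then its
coefficient on $c=(\sigma_0\subset\cdots)$ is annihilated by $\sum_{g\in
F_{\sigma_0}}g$.

Let $z$ be such a chain, and suppose that it is an $(n-1)$-cycle. By Lemma
A(2), $D$ is a regular cell complex whose cells are dual to the simplices of
$L$ of positive dimension. Being a cycle of top dimension, $z$ has a constant
coefficient $f(v,w)\in V$ on the oriented cell dual to each oriented edge
$vw$ of $L$. The cycle condition along the cells dual to triangles says that
$f$ is a simplicial 1-cocycle on $L$. As $L$ is contractible,
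$$f(v,w)=\varphi(w)-\varphi(v)$$
for a unique $V$-valued function $\varphi$ on the vertices with
$\varphi(o)=0$.

Write $\gamma*x=\omega(\gamma)\gamma x$ for $\gamma\in\G$ and $x\in V$. The
invariance of $z$ means that $f(\gamma v,\gamma w)=\gamma*f(v,w)$, so
\begin{equation}\label{eq:equivariant}
\varphi(\gamma v)=\varphi(\gamma o)+\gamma*\varphi(v).
\end{equation}
If $vw$ is an edge of $A$, then $W^+_{\{v,w\}}=\{1,s_vs_w\}$, and the
condition on coefficients gives
\begin{equation}\label{eq:sign}
(1+s_vs_w)\bigl(\varphi(v)-\varphi(w)\bigr)=0.
\end{equation}

\medskip\noindent
{\it Step 3: $\varphi$ vanishes.} By (\ref{eq:equivariant}), the map
$\gamma\mapsto\varphi(\gamma o)$ is a crossed homomorphism for the action
$*$, and it vanishes on $H$. The group $\G_k$ acts trivially, so the
restriction to $\G_k$ is a homomorphism to a rational vector space that
vanishes on $H\cap\G_k$. By Lemma \ref{seed}(1) this restriction is zero.
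Since $\G=\G_kH$, we conclude that $\varphi=0$ on $\G o$. Now
(\ref{eq:equivariant}) shows that the zero set of $\varphi$ is
$\G$-invariant.

Suppose that $\varphi=0$ on $\G v_0\cup\dots\cup\G v_{i-1}$, and let
$t_1,t_2,t_3$ be the parents of $v_i$. By (\ref{eq:sign}), each of the three
elements $s_{v_i}s_{t_a}$ sends $\varphi(v_i)$ to $-\varphi(v_i)$. Hence so
does their product $r_i$, and so does the odd power $r_i^q$. But $r_i^q$ is
trivial in $Q$, so $\varphi(v_i)=0$. By induction $\varphi=0$, and therefore
$z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
In view of Lemma \ref{onto}, it remains to bound $\cdq Q$. The exact sequence
$$0\to\Delta_{\{\G\}}\to\Delta_\cR\to\bigoplus_i\Q[\La'/\langle
r_i\rangle]\to0$$
gives, for every $\Q Q$-module $V$, an exact sequence
$$H_j(\La',\{\G\};V)\to H_j(\La',\cR;V)\to\bigoplus_iH_{j-1}(\langle
r_i\rangle;V).$$
For $j\geq n$ the first term vanishes by Lemma \ref{vanish}, and the last
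vanishes because $j-1\geq2$. Lemma \ref{excision} now gives $\cdq Q\leq n-1$.
\end{proof}

\section{Proof of Lemma A}\label{sec:A}

The point to watch is that subdividing in order to give a vertex its parents
creates new vertices, which need parents of their own. We get around this by
subdividing pairs of disjoint edges of a simplex. Every new vertex on one
edge is then adjacent to every new vertex on the other.

\subsection{The complex $Z$}

Give $X$ a $\G$-invariant smooth triangulation \cite{illman}, subdivided so
that the stabilizer of each simplex fixes it pointwise. The points with
nontrivial stabilizer form a subcomplex of codimension at least 3. Its
complement $X_0$ is simply connected, so $X_0/\G$ is a PL manifold with
fundamental group $\G$.

In the interior of an $n$-simplex choose a convex polyhedral $n$-ball $C$,
and cut it by a hyperplane into two $n$-balls $C_+$ and $C_-$ that meet in an
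$(n-1)$-ball $C_0$. Choose distinct points $x_1,\dots,x_b\in\partial C_0$,
and recall that $B_0=\{g_1H,\dots,g_bH\}$. Take a rose in $X_0/\G$ that
represents a basis of $H$, and join its vertex to the images of the $x_i$ by
arcs in suitable homotopy classes. Since $n\geq3$, this graph can be taken to
be PL embedded and to meet the image of $C$ only at these $b$ points. A lift
of the graph is then a tree $\Theta\subset X_0$ with stabilizer $H$. Its
translates $g\Theta$, $g\in\G/H$, are disjoint, their union meets $C$ exactly
in $\{x_1,\dots,x_b\}$, and the homotopy classes can be chosen so that
$x_i\in g_i\Theta$.

Subdivide equivariantly so that $\Theta$, $C_0$ and $C_\pm$ are subcomplexes,
and then subdivide barycentrically twice. Let $U$ be the simplicial
neighborhood of $\Theta$. It is a contractible regular neighborhood, and its
translates are disjoint and lie in $X_0$. Form a complex $Z$ from $X$ by
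replacing each $gU$ with the cone on $g\partial U$. Let $o$ be the cone point
that replaces $U$. Then $\G o=\G/H$, and we regard $B_0$ as a set of cone
points.

Collapsing the contractible subcomplexes $gU$ in $X$ gives the same space as
collapsing the cones in $Z$. Hence $Z$ is contractible. The space
$Z\setminus\G o$ is the exterior of $\bigcup gU$ with open collars attached.
It is a connected orientable PL manifold with orientation character $\omega$.

The intersection $C\cap g_iU$ is the star of $x_i$ in $C$, which is the cone
on $C\cap g_i\partial U$. So $Z$ contains a copy of the triangulated ball
$C$, in which $x_i$ has become $g_io$. In this copy, and in its translates,
replace the interior simplices by the three cells $C_0,C_+,C_-$. Now $Z$ is a
regular cell complex, and the $(n-1)$-cell $C_0$ has all of $B_0$ among its
vertices. All cells other than the cone points have finite stabilizers, and
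cells of dimension at least $n-2$ have trivial stabilizers.

\subsection{Wires and blocks}

Let $Z'$ be the barycentric subdivision of $Z$. It is a flag complex whose
vertices are labeled by the dimensions $0,\dots,n$ of the corresponding
cells. A {\it wire} is an edge of $Z'$ with labels $\{n-1,n\}$ or
$\{n-3,n-2\}$. Wires have trivial stabilizers. Every $n$-simplex of $Z'$
contains exactly two wires, and they are disjoint; we call such a pair {\it
linked}. In particular, every vertex of $Z'$ lies in the link of some wire.

Two $n$-simplices with a common face of codimension 1 share a wire. Since
$Z\setminus\G o$ is a connected manifold, the graph whose vertices are the
wires and whose edges are the linked pairs is connected. Let $e$ be the wire
given by $C_0\subset C_+$. Its link contains $B_0$. Let $e'$ be a wire linked
to $e$. In the graph of wires, choose a tree $\cT$ that contains the edge
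from $e$ to $e'$ and has exactly one wire from each $\G$-orbit.

The complex $L$ is obtained from $Z'$ by equivariantly subdividing every wire
into a path, with the number of new vertices specified below. Each simplex of
$Z'$ is subdivided as the join of its subdivided wires and its remaining
vertices. We call the vertices of $Z'$ {\it old} and the other vertices of
$L$ {\it new}.

Such a subdivision is flag. Indeed, given pairwise adjacent vertices of $L$,
the vertices and wires of $Z'$ that carry them span a simplex of $Z'$,
because $Z'$ is flag. The subdivision of this simplex is a full subcomplex of
$L$, and it is a join of flag complexes. Assertions (1) and (2) of Lemma A
are now clear. A new vertex on a wire $f$ is adjacent to every old vertex in
the link of $f$, and to every new vertex on a wire linked to $f$.

For each orbit of old vertices other than $\G o$, choose a representative $x$
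and a wire $f_x\in\cT$ whose link contains $x$. We now define a finite rooted
tree of disjoint sets of vertices, called {\it blocks}. The root is $B_0$,
and every other block has a {\it predecessor}.
\begin{itemize}
\item For each representative $x$ there is a block $\{x\}$. Its predecessor
is a block $B(x)$ of $b$ new vertices on $f_x$.
\item For each wire $f\in\cT$ there is a block $B(f)$ of new vertices on $f$.
If $f\neq e$, its predecessor is $B(f')$, where $f'$ is the neighbor of $f$
in $\cT$ in the direction of $e$. The predecessor of $B(x)$ is $B(f')$ for
some neighbor $f'$ of $f_x$ in $\cT$. Working from the leaves of $\cT$
towards $e$, we let $|B(f)|$ be $b$ plus the total size of the blocks whose
predecessor is $B(f)$.
\item Choose an even number $a\geq2$ with $2^ab\geq|B(e)|$. For $1\leq j\leq
a$ there is a block $B_j$ of $2^jb$ new vertices, lying on $e$ for odd $j$
and on $e'$ for even $j$. The predecessor of $B_j$ is $B_{j-1}$, and the
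predecessor of $B(e)$ is $B_a$.
\end{itemize}
We give each wire in $\cT$ exactly the number of new vertices required by its
blocks. This completes the definition of $L$.

By construction, every vertex of a block is adjacent in $L$ to every vertex
of its predecessor. If a block $B$ is the predecessor of any blocks, then
$|B|\geq b$ and those blocks have total size at most $2|B|$. The blocks other
than $B_0$ contain exactly one vertex from each orbit other than $\G o$. List
these vertices as $v_1,\dots,v_\ell$, so that each block comes after its
predecessor.

\subsection{The graph $A$}

We build a finite graph $A_0$, starting from the vertex set $B_0$ and adding
$v_1,\dots,v_\ell$ in turn. When $v_i$ is added, we join it to three vertices
of the predecessor $B$ of its block. These are its parents, and $v_i$ is
their {\it child}. We require that
\begin{itemize}
\item each of the three has fewer than 12 children so far,
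\item no two of them are adjacent in $L$, and
\item no two of them have a common neighbor in the graph built so far.
\end{itemize}
Such a choice exists. At most $6|B|$ edges ever join vertices of $B$ to their
children, so at least $|B|/2\geq500$ vertices of $B$ satisfy the first
requirement. All valences in the graph are at most 15. So choosing one parent
rules out that vertex, at most 2 vertices of $B$ adjacent to it in $L$, and
at most $15\cdot14=210$ further vertices. Two choices rule out at most
$426<500$ vertices.

The graph $A_0$ has no 4-cycle. If it had one, then the vertex of the cycle
that was added last would have two parents violating the third requirement.

If $v_i$ is new, then $\G_{v_i}=1$. If $v_i$ is old, then its parents are new
vertices in distinct $\G$-orbits, and these have trivial stabilizers. This
proves (3).

It remains to prove (4) for $A=\bigcup_\gamma\gamma A_0$. Every orbit of
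vertices meets exactly one block, and the resulting map from $A$ to the tree
of blocks sends edges to edges. So $A$ is bipartite and has no 3-cycle.

Every edge of $A$ has a new endpoint, and every new vertex lies in $\gamma
A_0$ for exactly one $\gamma$. A 4-cycle in $A$ cannot lie in a single
translate of $A_0$, and it can pass from one translate to another only at old
vertices. So it has the form $y,u,y',u'$ with $y,y'$ old and $u,u'$ new.
After translating, $u\in A_0$ and $u'\in\gamma A_0$ with $\gamma\neq1$. The
only new vertices with two old neighbors in $A_0$ are those of $B_1$, and
their old neighbors lie in $B_0$. Therefore $y,y'\in B_0\cap\gamma B_0$,
contrary to Lemma \ref{seed}(2). This proves Lemma A.\qed

\section{Proof of Lemma B}\label{sec:B}

We first check that everything except (4) holds for $J=1$. We then enlarge
$J$ by a sequence of fillings until (4) holds as well.

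\subsection{The group $\La$}

For a vertex $v\in\G v_i$ with $i\geq1$, let $T(v)$ be the set of its
neighbors in $A$ that lie in $\G v_0\cup\dots\cup\G v_{i-1}$. Thus $T(v_i)$
is the union of the $\G_{v_i}$-orbits of the parents $t_1,t_2,t_3$ of $v_i$.
It is finite, and it spans no edge of $A$. Put
$$M_i=W_{T(v_i)}\rtimes\G_{v_i}.$$
This group commutes with $s_{v_i}$, and by Lemma A(3)
\begin{equation}\label{eq:free}
M_i=\langle s_{t_1}\rangle*\langle s_{t_2}\rangle*\langle
s_{t_3}\rangle*\G_{v_i}.
\end{equation}

\begin{lemma}\label{intersect}
Let $i,j\geq1$ and $g\in\hG$. If $M_i\cap gM_jg^{-1}$ is infinite, then $i=j$
and $g\in M_i\times\langle s_{v_i}\rangle$.
\end{lemma}

\begin{proof}
Write $g=w\gamma$ with $w\in W$ and $\gamma\in\G$, and put $T=T(v_i)$ and
$T'=T(\gamma v_j)$. Then $W_T\cap wW_{T'}w^{-1}$ is infinite. Let $w_0$ be
the shortest element of $W_TwW_{T'}$. By Kilmoyer's theorem \cite[Chapter
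2]{ab}, the group $W_T\cap w_0W_{T'}w_0^{-1}$ is generated by those $s_t$,
$t\in T$, that equal $w_0s_{t'}w_0^{-1}$ for some $t'\in T'$. Distinct
generators of a right-angled Coxeter group are not conjugate. Since the
intersection is infinite, there are therefore two distinct vertices $t,u\in
T\cap T'$ such that $s_t$ and $s_u$ commute with $w_0$.

By Lemma A(4), $t$ and $u$ are not adjacent in $A$, and $v_i$ is their only
common neighbor in $A$. So $\gamma v_j=v_i$, which gives $i=j$ and
$\gamma\in\G_{v_i}$. The centralizer in $W$ of a generator is generated by
that generator and its neighbors in $A$. Hence $w_0\in\langle
s_{v_i}\rangle$, and the lemma follows.
\end{proof}

\begin{lemma}\label{hyperbolic}
The group $\La$ is hyperbolic, $W_\sigma^+$ is quasiconvex in $\La$ for every
simplex $\sigma$ of $L$, and $\cR$ is a peripheral family in $\La$.
\end{lemma}

\begin{proof}
The function on $\hG$ that sends $w\gamma$ to the Coxeter length of $w$ is
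subadditive. It follows that, for a finite set $T$ of vertices, $W_T$ is
undistorted in every finitely generated subgroup of $\hG$ that contains it.

Let $\hG_i$ be generated by $\G$ and $s_{v_0},\dots,s_{v_i}$. Put
$\hG_{-1}=\G$ and $M_0=H$. Comparing presentations, we see that for $0\leq
i\leq\ell$
$$\hG_i=\hG_{i-1}*_{M_i}\bigl(M_i\times\langle s_{v_i}\rangle\bigr).$$
The subgroup $M_i$ is undistorted and almost malnormal in $\hG_{i-1}$. For
$i=0$ this is Lemma \ref{seed}. For $i\geq1$ it follows from the previous
paragraph and Lemma \ref{intersect}. An amalgam of two hyperbolic groups is
hyperbolic if the edge group is quasiconvex in both and almost malnormal in
one \cite{bf:combination,km}. By induction $\hG=\hG_\ell$ is hyperbolic, and
so is its index 2 subgroup $\La$. The groups $W_\sigma^+$ are undistorted,
hence quasiconvex.

The members of $\cR$ are quasiconvex, since $\G$ is a retract of $\La$ and
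the others are infinite cyclic. Conjugates of $\G$ meet $W$ trivially, so
they meet each $\langle r_i\rangle$ trivially.

Suppose that $\G\cap w\G w^{-1}$ is infinite, where $w\in W^+$. Being an
infinite subgroup of a hyperbolic group, it contains an element $\gamma$ of
infinite order. Applying the retraction to $\G$ shows that $w^{-1}\gamma
w=\gamma$. So $\gamma$ preserves the finite set of vertices that occur in a
reduced word for $w$, and a positive power of $\gamma$ fixes each of them.
Only the vertices of $\G o$ have infinite stabilizers, and $H$ is malnormal.
So this set has at most one element. As $w$ is even, $w=1$.

Finally, suppose that $\langle r_i\rangle\cap g\langle r_j\rangle g^{-1}$ is
infinite, where $g\in\La$. Let $y=s_{t_1}s_{t_2}s_{t_3}\in M_i$, so that
$r_i=s_{v_i}y$ and $r_i^2=y^2$. Lemma \ref{intersect} gives $i=j$ and $g\in
M_i\times\langle s_{v_i}\rangle$. By normal forms in the free product
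(\ref{eq:free}), an element of $M_i$ that conjugates a nontrivial power of
$y$ into $\langle y\rangle$ lies in $\langle y\rangle$. Thus $g$ lies in the
even part of $\langle y\rangle\times\langle s_{v_i}\rangle$, which is
$\langle r_i\rangle$.
\end{proof}

\subsection{The complex $\Sigma$}

For $\sigma\subset\tau$, the interval $[wW_\sigma,wW_\tau]$ in the poset of
cosets is a Boolean lattice, so its realization is a cube. These cubes make
$\Sigma$ a finite dimensional cube complex on which $\La$ acts cocompactly.

\begin{lemma}\label{sigma}
$\Sigma$ is CAT(0).
\end{lemma}

\begin{proof}
The complex $\Sigma$ is the development of the simple complex of groups
$\{W_\sigma\}$ over the cone on $L'$. Since $A\subset L$, every defining
relation of $W$ holds in some $W_\sigma$, so $W$ is the direct limit of these
groups. Hence $\Sigma$ is simply connected \cite[II.12.20]{bh}.

The link of the vertex $W_\sigma$ is the join of the link of $\sigma$ in $L$
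with the Coxeter complex of $W_\sigma$. The first factor is flag because $L$
is. The second is the nerve of the cosets of the subgroups
$W_{\sigma\setminus\{v\}}$, $v\in\sigma$, in $W_\sigma$. It is flag by the
Helly property for convex subcomplexes of the Davis complex of $W_\sigma$.
Gromov's criterion \cite[II.5.20]{bh} finishes the proof.
\end{proof}

The stabilizer in $\La$ of the cube $[W_\sigma,W_\tau]$ is
$W_\sigma^+\rtimes\G_\tau$, where $\G_\emptyset=\G$. It fixes the cube
pointwise. So the cube stabilizers are of two kinds.
\begin{itemize}
\item Those of the {\it first kind} are the $\hG$-conjugates of $\G$ and of
$H$. They occur when $\tau$ is empty or is a vertex in $\G o$.
\item All others are of the {\it second kind}. Each contains a
$\hG$-conjugate of some $W_\sigma^+$ with finite index. So it is quasiconvex,
virtually special, and virtually contained in $W^+$.
\end{itemize}
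Let $\cS$ be a finite family of representatives of the $\La$-conjugacy
classes of stabilizers of the second kind.

\begin{lemma}\label{axis}
Let $J\lhd\La$ be contained in $W^+$, and suppose that $\Sigma/J$ is a CAT(0)
cube complex. Then no nonzero power of $r_i$ fixes a point of $\Sigma/J$.
\end{lemma}

\begin{proof}
Let $t_1,t_2,t_3$ be the parents of $v_i$, and extend the indices
periodically. Consider the bi-infinite edge path in $\Sigma$ with vertices
$$\dots,\ W_\emptyset,\ W_{\{t_1\}},\ s_{t_1}W_\emptyset,\
s_{t_1}W_{\{t_2\}},\ s_{t_1}s_{t_2}W_\emptyset,\
s_{t_1}s_{t_2}W_{\{t_3\}},\ \dots$$
The element $r_i^2=(s_{t_1}s_{t_2}s_{t_3})^2$ translates this path.

At a vertex $wW_\emptyset$, the two edges of the path correspond to two
parents, which are non-adjacent in the link $L$. At a vertex $wW_{\{t\}}$,
they correspond to the two points of the Coxeter complex of $W_{\{t\}}$,
which are again non-adjacent. So the path is a local geodesic. The
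stabilizers of its vertices meet $W^+$ trivially, so their links are
unchanged in $\Sigma/J$. The image of the path is thus a local geodesic in a
CAT(0) space, and hence is an axis for $r_i^2$.
\end{proof}

\subsection{Induction on the height}

Call a normal subgroup $J\lhd\La$ {\it admissible} if it is contained in
$W^+$, assertions (1) and (2) of Lemma B hold, $\Sigma/J$ is a CAT(0) cube
complex, and the images of the members of $\cS$ in $\La/J$ are quasiconvex
and virtually special. By Lemmas \ref{hyperbolic} and \ref{sigma}, the
trivial subgroup is admissible. Choose an admissible $J$ for which the image
$\overline\cS$ of $\cS$ in $\bL=\La/J$ has the least possible height $h$.

\medskip\noindent
{\it Claim.} $h=0$.
\medskip

Suppose that $h>0$, and let $\cP$ be the peripheral family in $\bL$ that
Theorem \ref{height} provides for $\overline\cS$. Each $P\in\cP$ has a finite
index subgroup that is conjugate into a member of $\overline\cS$. This has
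three consequences: $P$ is residually finite, $P$ is virtually contained in
$W^+/J$, and $P$ has a finite orbit in $\Sigma/J$, hence a fixed point there.

By Lemma \ref{axis}, the conjugates of $P$ meet each $\langle r_i\rangle$
trivially. The homomorphism $\bL\to\G$ with kernel $W^+/J$ sends the image of
a stabilizer of the first kind isomorphically onto $\G$ or onto a conjugate
of $H$. These images are therefore undistorted in $\bL$, and they meet the
conjugates of $P$ in finite groups. In particular they are full, and every
filling of $\cP$ is an $S$-filling for each of them. It also follows that
$\cP\cup\cR$ is a peripheral family in $\bL$. The cube stabilizers for the
action of $\bL$ on $\Sigma/J$ are the images of those for the action of $\La$
on $\Sigma$, so the hypotheses of Theorem \ref{cat0} hold for $\cP$.

For each $P\in\cP$ choose a finite index normal subgroup $N_P\lhd P$
contained in $\dot P\cap(W^+/J)$. By residual finiteness, the resulting
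filling can be made as long as we like. Write it as $\La/J'$. Then $J'\subset
W^+$, and for a sufficiently long choice we have the following.
\begin{itemize}
\item Assertions (1) and (2) of Lemma B hold for $J'$. This is Theorem
\ref{dehn} for the family $\cP\cup\cR$, with trivial kernels on the members
of $\cR$.
\item $\Sigma/J'$ is a CAT(0) cube complex, by Theorem \ref{cat0}.
\item The images of the members of $\cS$ in $\La/J'$ are quasiconvex and
virtually special, and form a family of height less than $h$, by Theorem
\ref{height}.
\end{itemize}
So $J'$ is admissible, which contradicts the choice of $J$. This proves the
claim.

Since $h=0$, every stabilizer of the second kind has finite image in $\La/J$.
Each $W_\sigma^+$ is trivial or lies in such a stabilizer, so (4) holds.
Assertion (3) holds because CAT(0) spaces are contractible. This proves Lemma
B.\qed

\end{document}
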